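# The linearized anisotropic Calderón problem with local data, for analytic and for generic metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension at least three, we determine the kernel of the derivative of the Dirichlet-to-Neumann map with respect to the metric, at every real-analytic metric. It consists exactly of the infinitesimal changes of coordinates. The perturbation need only be in $L^2$, the measurements may be confined to any open part of the boundary, and nothing is assumed about topology, curvature or geodesics. We deduce the same statement for a residual set of smooth metrics on every compact connected manifold with boundary.

## 1. Introduction

### The problem

Let $(M,g)$ be a compact connected smooth Riemannian $n$-manifold with interior $\Omega$, nonempty boundary and outer normal $\nu$. For a nonempty open set $\Gamma\subset\partial M$, put
$$\mathcal H_\Gamma=\{u\in C^\infty(M):\Delta u=0,\ \operatorname{supp}(u|_{\partial M})\subset\Gamma\}.$$
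The local Dirichlet-to-Neumann map is the form $Q_g(f_1,f_2)=\int_M\langle du,dv\rangle$, where $u,v\in\mathcal H_\Gamma$ have boundary values $f_1,f_2$. Its derivative in the direction of a symmetric 2-tensor $h$ is
$$-\tfrac12\int_M\langle h,S(u,v)\rangle,\qquad S(u,v)=du\otimes dv+dv\otimes du-\langle du,dv\rangle g .$$
Write $DX=\frac12\mathcal L_Xg$ and
$$\mathcal X_\Gamma=\{X\in H^1(M;TM):X|_\Gamma=0,\ X\text{ is tangent to }\partial M\}.$$
The derivative vanishes on $D\mathcal X_\Gamma$ (see §2). The linearized anisotropic Calderón problem asks for the converse. It has a full version and a scalar version.

- **(I$_\Gamma$)** If $h\in L^2$ and $\int_M\langle h,S(u,v)\rangle=0$ for all $u,v\in\mathcal H_\Gamma$, then $h\in D\mathcal X_\Gamma$.
- **(II$_\Gamma$)** If $f\in L^2$ and $\int_M fuv=0$ for all $u,v\in\mathcal H_\Gamma$, then $f=0$.

Throughout, $n\ge3$ in tensor statements and $n\ge2$ in scalar statements. For $n=2$, (I$_\Gamma$) fails by conformal invariance.

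### Best previous results

This account is from memory, since I could not search the literature.

- **Euclidean metric, full data.** The scalar statement is due to Calderón [3]. Tensor perturbations were treated by Sharafutdinov [14].
- **Euclidean metric, local data.** Dos Santos Ferreira, Kenig, Sjöstrand and Uhlmann [6] proved (II$_\Gamma$). Sjöstrand and Uhlmann [16] treated scalar perturbations of an analytic potential, measured on an analytic piece of the boundary.
- **Curved metrics, scalar version, full data.** This is known on conformally transversally anisotropic manifolds with injective transversal ray transform [5, 7], and on certain Kähler manifolds [8]. Krupchyk, Liimatainen and Salo [11] proved it for domains in $\mathbb R\times M_0$, where $M_0$ is analytic and satisfies a condition on pairs of geodesics.
- **The nonlinear problem.** Uniqueness is known when both metrics are analytic [12]. That does not give injectivity of the derivative. For instance, it does not address perturbations compactly supported in $\Omega$.

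The later work I know that is related to the source paper [1], on momentum ray transforms and polyharmonic operators, has Euclidean backgrounds. I know of no proof of either statement for general analytic metrics or generic smooth metrics when $n\geq3$, even with $\Gamma=\partial M$.

### New results

**Theorem A.** Let $M$ be a compact connected domain with nonempty $C^\infty$ boundary in a real-analytic Riemannian manifold without boundary. Then (I$_\Gamma$) and (II$_\Gamma$) hold for every nonempty open $\Gamma\subset\partial M$. The field $X\in\mathcal X_\Gamma$ with $h=DX$ is unique, and it is smooth on $M$ if $h$ is.

**Theorem B.** Let $M$ be any compact connected smooth manifold with nonempty boundary. There is a dense $G_\delta$ set of metrics, in the $C^\infty$ topology, for which (I$_\Gamma$) and (II$_\Gamma$) hold for all nonempty open $\Gamma$.

Compared with [11], Theorem A removes the product structure, the geodesic condition and the need for full data, and it covers tensors. I do not claim the result for every smooth metric, nor the nonlinear anisotropic conjecture.

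Both theorems come from a unique continuation principle. Let $G$ be the Dirichlet Green operator, so that $\Delta G\varphi=\varphi$ and $G\varphi|_{\partial M}=0$. Put
$$\mathcal B_h(\varphi,\psi)=\int_M\langle h,S(G\varphi,G\psi)\rangle,\qquad \mathcal B_f(\varphi,\psi)=\int_M f\,G\varphi\,G\psi .$$
We say that such a form *vanishes on* $U$ if it vanishes for all $\varphi,\psi\in C_c^\infty(U)$.

**Theorem C.** Let $g$ be smooth on $M$ and analytic in $\Omega$, and let $U\subset\Omega$ be nonempty and open.

1. If $h\in L^2$ and both $h$ and $\mathcal B_h$ vanish on $U$, then $h=DX$ with $X\in H^1(M)$ and $X|_U=0$.
2. If $f\in L^2$ and both $f$ and $\mathcal B_f$ vanish on $U$, then $f=0$.

### The idea and its sources

Agrawal, Krishnan and Sahoo [1], extending [9], prove that a tensor field is potential if its Saint-Venant tensor and its ray-transform normal operator vanish on one open set. Their key idea is to apply unique continuation to the gauge-invariant Saint-Venant tensor instead of the field itself.

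We use this idea with $\mathcal B_h$ in place of the normal operator. On a curved manifold the Saint-Venant operator no longer annihilates potential fields. However, a twice-integrated version of it has an exact curved analogue (§5), and products of harmonic functions control that tensor.

I also borrow the following ideas:

- analytic WKB expansions [15];
- reading the linearized data as a Laplace transform [16];
- the local-to-global scheme of [6];
- the normal gauge of tensor tomography, as in [10];
- identifying points by harmonic functions [12, 13].

Lemma 3 is a support theorem of Boman–Quinto type [2], proved here by a quantitative form of Strichartz's moment argument [17].

## 2. Preliminaries

All pairings are extended complex bilinearly. We identify vectors and covectors using $g$. For an analytic metric, harmonic distributions are analytic, so they have the unique continuation property.

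Direct differentiation gives $\operatorname{div}S(u,v)=\Delta u\,dv+\Delta v\,du$. Hence, for $X\in H^1$ and smooth $u,v$,
$$\int_M\langle DX,S(u,v)\rangle=-\int_M(\Delta u\,Xv+\Delta v\,Xu)+\int_{\partial M}S(u,v)(X,\nu).\tag{1}$$
Without the boundary term, this also holds for distributions $X$ compactly supported in $\Omega$. For $u,v\in\mathcal H_\Gamma$,
$$S(u,v)(X,\nu)=\langle X,\nu\rangle\,\partial_\nu u\,\partial_\nu v\quad\text{on }\partial M\setminus\Gamma.\tag{2}$$
Thus $D\mathcal X_\Gamma$ lies in the kernel of the derivative, for every smooth metric.

We use Korn's inequality on a compact manifold with smooth boundary (see [4]):
$$\|X\|_{H^1}\le C(\|DX\|_{L^2}+\|X\|_{L^2}).$$

**Lemma 1.** Let $g$ be smooth.

1. If $X\in H^1(M)$ and $DX$ is smooth on $M$, then $X$ is smooth on $M$.
2. For $X\in H^1(M)$ vanishing on a fixed nonempty open subset of $\Omega$ or of $\partial M$, we have $\|X\|_{H^1}\le C\|DX\|_{L^2}$.
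3. If $X\in H^1_{\rm loc}(\Omega)$ vanishes on a ball and $DX\in L^2(M)$, then $X\in H^1(M)$.

*Proof.* With $h=DX$, commuting derivatives gives
$$\nabla_i\nabla_jX_k=\nabla_ih_{jk}+\nabla_jh_{ik}-\nabla_kh_{ij}+(\text{curvature}\cdot X)_{ijk}.$$
Bootstrapping proves part 1.

The identity also shows that a Killing field is determined by $(X,\nabla X)$ at one point. If it vanishes on a piece of hypersurface, then the skew map $\nabla X$ vanishes on a hyperplane there. Hence $\nabla X=0$ there and $X\equiv0$. Part 2 now follows from Korn's inequality and Rellich compactness.

For part 3, note that the estimate in part 2 holds uniformly for metrics $C^1$-close to $g$. Let $\Theta_t$ be the flow of a smooth field that points inward on $\partial M$ and vanishes on a smaller ball. For small $t>0$, apply part 2 to $\Theta_t^*X$ and the metric $\Theta_t^*g$. This bounds $\|X\|_{H^1(\Theta_tM)}$ uniformly as $t\downarrow0$. ∎

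**Lemma 2.** Let $g$ be analytic in $\Omega$ and let $U\subset\Omega$ be nonempty and open. For each $p\in\Omega$, the covectors $d(G\psi)(p)$ with $\psi\in C_c^\infty(U)$ span $T_p^*M$.

*Proof.* Suppose $\xi\in T_pM$ annihilates them. The distribution $T(\psi)=\xi(G\psi)$ satisfies $(\Delta T)(\zeta)=\xi\zeta$. It is harmonic on the connected set $\Omega\setminus\{p\}$ and vanishes on $U$, so it is supported at $p$. If $T\neq0$, then $\Delta T$ has order at least two, which is false. Hence $T=0$ and $\xi=0$. ∎

## 3. A support lemma

Write $x=(x',x_n)$. For $y\in\mathbb R^{n-1}$, put
$$K=\{x_n\ge|x'|^2\},\qquad \ell_y(x)=x_n-y\cdot x',\qquad e_j(t)=\frac{\max(t,0)^j}{j!}.$$
For small $(y,s)$, the set $K\cap\{\ell_y\le s\}$ is compact and lies in an arbitrarily small neighbourhood of $0$. So the pairings below depend only on germs at $0$.

**Lemma 3.** Let $F$ be a vector-valued distribution near $0\in\mathbb R^n$, of order at most $m-1$ and supported in $K$. Let $A(x,y,s)$ be a matrix, analytic near $0$, with $A(0)$ injective. If
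$$\big\langle A(\cdot,y,s)F,\ e_m(s-\ell_y)\big\rangle=0$$
for all small real $(y,s)$, then $F=0$ near $0$.

*Proof.* **Step 1: an identity for moments.** Multiplying by a left inverse of $A(0)$, we may assume $A$ is square and invertible. Replacing $F$ by $A(x,0,x_n)F$, we may assume $A(x,0,x_n)=\mathrm{Id}$.

Expansion in powers of $s-\ell_y$ gives
$$A\,e_m(s-\ell_y)=\sum_{k\ge0}A_k(x,y)\,e_{m+k}(s-\ell_y).$$
Here $A_0(x,0)=\mathrm{Id}$, and the $A_k$ are holomorphic with $\|A_k\|\le C^{k+1}k!$ on a polydisc of some radius $\rho$. Thus $A_{k\gamma}(x)=\partial_y^\gamma A_k(x,0)/\gamma!$ satisfies
$$\|A_{k\gamma}\|\le C^{k+1}k!\,\rho^{-|\gamma|}.$$

Let $\beta\in\mathbb N_0^{n-1}$ and $b=|\beta|$. Each term of the series, paired with $F$, vanishes for $s<-|y|^2/4$. Integrating the hypothesis $b$ times in $s$ therefore replaces $e_{m+k}$ by $e_{m+k+b}$. The new series converges in $C^{m+b-1}$ on a neighbourhood independent of $b$. Applying $\partial_y^\beta$ at $y=0$ gives
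$$\sum_{k\ge0}\sum_{\gamma\le\beta}\frac{\beta!}{(\beta-\gamma)!}\big\langle A_{k\gamma}F,\ x'^{\beta-\gamma}e_{m+k+|\gamma|}(s-x_n)\big\rangle=0\tag{3}$$
on an interval about $s=0$ that is independent of $\beta$. The term with $(k,\gamma)=(0,0)$ is
$$\mu_\beta(s):=\langle F,x'^\beta e_m(s-x_n)\rangle .$$

**Step 2: a norm.** Choose $L$ large and then $\delta>0$ small, so that (3) holds on $[0,\delta]$ and
$$2^{m+n}C\sum_{(k,\gamma)\ne(0,0)}(C\delta)^k(\rho L)^{-|\gamma|}\le\tfrac12,$$
$$L\delta\le\rho/4,\qquad 3\delta\le\rho/2,\qquad K\cap\{x_n\le\delta\}\subset\{|x|<\rho/8\}.$$
Set
$$\lambda(s)=\rho/4+Ls,\qquad N=\sup_\alpha\sup_{0\le s\le\delta}\lambda(s)^{-|\alpha|}|\mu_\alpha(s)|.$$
Then $N<\infty$, because the $C^{m-1}$ norm of $x'^\alpha$ on $\{|x|<\rho/8\}$ is $O((\rho/4)^{|\alpha|})$.

Let $I$ denote integration from $0$ to $s$. It raises the index of $e_j$ by one in these pairings. Since $\lambda$ is increasing, $I^l\lambda^a\le \lambda^as^l/l!$. Writing $x_n=s-(s-x_n)$, we get
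$$|\langle F,x'^\alpha x_n^ie_m(s-x_n)\rangle|\le N\lambda^{|\alpha|}s^i\sum_{l=0}^i\binom il\binom{m+l}l\le2^m(3s)^iN\lambda^{|\alpha|}.$$
Let $E(x)$ be a bounded holomorphic matrix on the polydisc. Sum its Taylor series, using $\lambda\le\rho/2$ and $3s\le\rho/2$, and then integrate $j$ times. This gives
$$|\langle EF,x'^\alpha e_{m+j}(s-x_n)\rangle|\le2^{m+n}\sup\|E\|\;N\,I^j\lambda^{|\alpha|}.\tag{4}$$

**Step 3: contraction.** For $\gamma\le\beta$ and $j=|\gamma|$,
$$\frac{\beta!}{(\beta-\gamma)!}\le\frac{b!}{(b-j)!},\qquad I^{k+j}\lambda^{b-j}\le\frac{\delta^k}{k!}\,\frac{(b-j)!}{b!}\,L^{-j}\lambda^b.$$
Inserting these bounds and (4) into (3) yields $|\mu_\beta|\le\frac12N\lambda^b$. Hence $N\le N/2$, so $N=0$.

For $\zeta\in C_c^\infty(-\delta,\delta)$, integrating $\mu_\alpha=0$ against $\zeta^{(m+1)}$ gives $\langle F,x'^\alpha\zeta(x_n)\rangle=0$. Polynomials are dense in $C^\infty(\mathbb R^{n-1})$, so $F=0$ near $0$. ∎

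## 4. From harmonic functions to half-space integrals

In §§4–6, $g$ is as in Theorem C. Fix analytic coordinates on a box $V\Subset\Omega$ centred at $p$, in which
$$g=dx_n^2+g',\qquad g'=\sum_{i,j<n}g_{ij}(x)\,dx_i\,dx_j.$$
Put $O=V\setminus K$. Let $\omega=\sum_{i<n}\omega_i\,dx_i$ be a real unit covector at $p$. The operators $d,\nabla,\Delta$ act in $x$.

**Lemma 4.** There are functions $\theta,a_0,a_1,\dots$ of $(x,y,s)$, holomorphic on a common neighbourhood of $0\in\mathbb C^{2n}$, such that
$$\langle d\theta,d\theta\rangle=0,\qquad \theta=i\,\omega\cdot x'\ \text{ on }\{\ell_y=s\},\qquad d\theta(0)=dx_n+i\omega,$$
$$(2\nabla\theta+\Delta\theta)a_k=\Delta a_{k-1},\qquad a_0(0)=1,\qquad |a_k|\le C^{k+1}k!,$$
where $a_{-1}=0$.

*Proof.* Use $\sigma=\ell_y-s$ as a variable in place of $x_n$. At the origin the eikonal equation reads $(\partial_\sigma\theta)^2=1$. The root $1$ is simple, so the Cauchy–Kovalevskaya theorem gives $\theta$.

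The vector field $2\nabla\theta$ is transversal to $\{\sigma=0\}$. Choose holomorphic coordinates $(z,t)\in\mathbb C^{2n-1}\times\mathbb C$ in which the field is $\partial_t$ and the hypersurface is $\{t=0\}$. Put
$$a_0=\exp\Big(-\int_0^t\Delta\theta\Big),\qquad a_k=a_0q_k,\qquad q_0=1,\qquad q_{k+1}=\int_0^t a_0^{-1}\Delta(a_0q_k).$$
These solve the transport equations.

For the bound, write $\ll$ for majorization of Taylor coefficients, and let
$$R=\big(1-(z_1+\dots+z_{2n-1}+t)/r\big)^{-1}.$$
For small $r$, the coefficients of the second-order operator $q\mapsto a_0^{-1}\Delta(a_0q)$ are majorized by a multiple of $R$. If $q_k\ll M_kR^{2k+1}$, then
$$a_0^{-1}\Delta(a_0q_k)\ll C_1(2k+1)(2k+2)M_kR^{2k+4}.$$
Integration gives $q_{k+1}\ll C_1r(2k+1)M_kR^{2k+3}$. So we may take $M_k=(2C_1r)^kk!$, which proves the bound on a small polydisc. ∎

To treat both problems at once, let $P(u,v)$ denote either $S(u,v)$ or $uv$.

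**Proposition 5.** Let $F$ be a continuous linear functional on the $C^{m-1}$ symmetric 2-tensors, respectively functions, on $M$. Suppose that $F=0$ on $O$ and
$$\langle F,P(G\varphi,G\psi)\rangle=0\qquad\text{for all }\varphi,\psi\in C_c^\infty(O).$$
Then there is $A_\omega(x,y,s)$, analytic near $0$, such that
$$\langle F,A_\omega\,e_m(s-\ell_y)\rangle=0$$
for all small real $(y,s)$, the pairing being taken near $p$. Moreover, $A_\omega(0)=2^{m+1}(\omega\otimes\omega-g')$ in the tensor case, and $A_\omega(0)=2^m$ in the scalar case.

*Proof.* **Step 1: approximate solutions.** For real arguments, $\operatorname{Re}\theta$ vanishes on $\{\ell_y=s\}$. Hence
$$\Phi:=2\operatorname{Re}\theta=c\,(\ell_y-s),$$
with $c(x,y,s)$ real-analytic and $c(0)=2$.

In the scalar case put $d_0=0$ and $P_k=\sum_{i+j=k}a_i\bar a_j$. In the tensor case put $d_0=2$, $b_k=a_k\,d\theta-da_{k-1}$, and
$$P_k=\sum_{i+j=k}\big(b_i\otimes\bar b_j+\bar b_j\otimes b_i-\langle b_i,\bar b_j\rangle g\big).$$
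Then $P_0(0)=1$ in the scalar case and $P_0(0)=2(\omega\otimes\omega-g')$ in the tensor case.

After enlarging $C\ge1$, the holomorphic extensions of $a_k,b_k,P_k$ are bounded by $C^{k+1}k!$ on a fixed neighbourhood of $0$. On a smaller one, their derivatives of any fixed order are $O(C^kk!)$.

Set $\varepsilon=1/(8C)$ and $t_0=\varepsilon/4$. Choose a real $\chi\in C_c^\infty(V)$ equal to $1$ near $0$. Take its support so small that, near $\operatorname{supp}\chi$ and for small $(y,s)$, the preceding bounds hold, $c>0$, and $|\Phi|\le t_0$. For large $\tau$, put
$$\kappa=\lfloor\varepsilon\tau\rfloor,\qquad u_\tau=e^{-\tau\theta}\sum_{k\le\kappa}\tau^{-k}a_k.$$
For $k\le\kappa$ we have $C^kk!\,\tau^{-k}\le e^{-k}$. Therefore, in every fixed $C^j$ norm near $\operatorname{supp}\chi$,
$$\Delta u_\tau=e^{-\tau\theta}\tau^{-\kappa}\Delta a_\kappa=O(e^{-\varepsilon\tau/2}),\tag{5}$$
$$P(u_\tau,\bar u_\tau)=\tau^{d_0}e^{-\tau\Phi}\sum_{k\le\kappa}\tau^{-k}P_k+O(e^{-\varepsilon\tau/2}).\tag{6}$$
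Indeed, (6) omits $O(\tau^2)$ products of amplitudes, each of size $O(e^{-\kappa})$, while $e^{-\tau\Phi}\le e^{\varepsilon\tau/4}$.

**Step 2: exact solutions.** On the compact set $K\cap\operatorname{supp}d\chi$ we have $x_n>0$. Choose $c_0\in(0,\varepsilon)$ with $\Phi(x,0,0)>3c_0$ there. The compact set
$$\operatorname{supp}d\chi\cap\{\Phi(\cdot,0,0)\le3c_0\}$$
then lies in $O$. Choose $\eta\in C_c^\infty(O)$ equal to $1$ near it.

For all sufficiently small $(y,s)$ we have:

- $\Phi\ge2c_0$ near $\operatorname{supp}d\chi\cap\operatorname{supp}(1-\eta)$, and in particular near $K\cap\operatorname{supp}d\chi$;
- $\Phi\ge-c_0/2$ near $K\cap\operatorname{supp}\chi$.

Fix such a pair $(y,s)$, and put
$$\varphi_\tau=\eta[\Delta,\chi]u_\tau\in C_c^\infty(O),\qquad r_\tau=\chi\Delta u_\tau+(1-\eta)[\Delta,\chi]u_\tau.$$
Then $G\varphi_\tau=\chi u_\tau-Gr_\tau$. By (5), the first bound on $\Phi$ and elliptic regularity, $Gr_\tau=O(e^{-c_0\tau/2})$ in every $C^j(M)$. By the second bound, $\chi u_\tau=O(\tau^je^{c_0\tau/4})$ in $C^j$ near $\operatorname{supp}F$.

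Now expand the identity $\langle F,P(G\varphi_\tau,G\bar\varphi_\tau)\rangle=0$. The terms containing $Gr_\tau$ or its conjugate tend to zero. The remaining terms containing $d\chi$ also tend to zero, by the first bound on $\Phi$. Hence $\langle F,\chi^2P(u_\tau,\bar u_\tau)\rangle\to0$, and (6) gives
$$\Big\langle F,\ \chi^2e^{-\tau\Phi}\sum_{k\le\kappa}\tau^{-k}P_k\Big\rangle=O(1)\qquad(\tau\to+\infty).\tag{7}$$

**Step 3: inverting a Laplace transform.** For $|t|\le2t_0$, define
$$Z(t,x)=\sum_{k\ge0}P_k\,e_{m+k}(t-\Phi).$$
The $x$-derivatives of order at most $m-1$ of the $k$th term are bounded by a constant times
$$C^kk!\sum_{j=k+1}^{k+m}e_j(t-\Phi).\tag{8}$$
For $|t|\le 2t_0$ this is $O((3Ct_0)^k)=O(e^{-k})$. So $Z$ is continuous in $t$ with values in $C^{m-1}$.

We claim that, in $C^{m-1}$ near $\operatorname{supp}\chi$,
$$\int_{-2t_0}^{2t_0}e^{-\tau t}Z\,dt=\tau^{-m-1}e^{-\tau\Phi}\sum_{k\le\kappa}\tau^{-k}P_k+O(1).\tag{9}$$
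The terms with $k>\kappa$ contribute $O(e^{2t_0\tau-\kappa})=O(1)$. For $k\le\kappa$, integration over $[-2t_0,\infty)$ gives exactly the displayed main term. To bound the added tails, use (8) and $e_j(r)\le(2/\tau)^je^{\tau r/2}$. Their sum is at most a constant times
$$\sum_{k\le\kappa}(2C\varepsilon)^k\int_{2t_0}^\infty e^{-\tau t}e^{\tau(t+t_0)/2}\,dt=O(1).$$
This proves (9).

Let $J(t)=\langle F,\chi^2Z(t,\cdot)\rangle$, a continuous function. By (7) and (9), the entire function
$$\widehat J(\tau)=\int_{-2t_0}^0e^{-\tau t}J(t)\,dt$$
is bounded on the positive real axis. It has exponential type and is bounded on $\operatorname{Re}\tau\le0$. By the Phragmén–Lindelöf theorem in the two remaining quadrants, it is bounded, hence constant. It tends to $0$ as $\tau\to-\infty$, so it vanishes. Thus $J=0$ on $[-2t_0,0]$.

Finally, $Z(0,\cdot)=A_\omega\,e_m(s-\ell_y)$, where
$$A_\omega=\sum_{k\ge0}\frac{m!}{(m+k)!}\,c^{m+k}P_k\,(s-\ell_y)^k.$$
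This series converges on a complex neighbourhood of $0$, and $A_\omega(0)=2^mP_0(0)$. For small $(y,s)$ we have $\chi=1$ near $K\cap\{\ell_y\le s\}$. So $J(0)=0$ is the required identity. ∎

## 5. The integrated Saint-Venant tensor

**Proposition 6.** Let $B$ be an open ball whose closure lies in an analytic chart of $\Omega$, and let $p\in\partial B$.

1. If $h\in L^2$ and $\mathcal B_h$ both vanish on $B$, then $h=DY$ near $p$ with $Y\in H^1$. Moreover, $Y$ vanishes on an open subset of $B$ whose closure contains $p$.
2. If $f\in L^2$ and $\mathcal B_f$ both vanish on $B$, then $f=0$ near $p$.

*Proof.* Take a smaller ball internally tangent to $B$ at $p$. Use analytic Fermi coordinates for its boundary, with $x_n>0$ outside it. The two spheres separate quadratically. After rescaling $x'$ and shrinking $V$, we are therefore in the setting of §4, with $O=V\setminus K\subset B$.

Part 2 follows at once from Proposition 5 and Lemma 3.

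For part 1, solve $(DY)_{in}=h_{in}$ in $V$ for $1\le i\le n$, with $Y=0$ for $x_n<0$. In terms of the Christoffel symbols, these equations are
$$\partial_nY_n=h_{nn},\qquad \partial_nY_i-2\sum_{j<n}\Gamma_{in}^jY_j=2h_{in}-\partial_iY_n\quad(i<n).$$
They are linear ordinary differential equations in $x_n$, and variation of constants gives a distributional solution. It is supported in $K$, because $K$ is preserved when $x_n$ increases.

Take $\zeta\in C_c^\infty(V)$ equal to $1$ near $p$, and set
$$F=h-D(\zeta Y).$$
Near $p$, this tensor satisfies $F_{in}=0$. It is the integrated Saint-Venant tensor mentioned in §1: for the Euclidean metric in Cartesian coordinates, the same construction gives
$$\partial_n^2F_{ij}=\partial_n^2h_{ij}+\partial_i\partial_jh_{nn}-\partial_n\partial_ih_{jn}-\partial_n\partial_jh_{in}.$$

The functional $F$ has finite order and vanishes on $O$. Since $Y=0$ on $O$, formula (1) gives
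$$\langle F,S(G\varphi,G\psi)\rangle=\mathcal B_h(\varphi,\psi)=0\qquad(\varphi,\psi\in C_c^\infty(O)).$$
So Proposition 5 applies for every $\omega$, with one common $m$.

We next check injectivity at the origin. Suppose a tangential symmetric tensor $T$ at $p$ satisfies $\langle T,\omega\otimes\omega-g'\rangle=0$ for all unit tangential $\omega$. Then $T=(\operatorname{tr}T)g'$. Taking traces gives $(n-2)\operatorname{tr}T=0$, so $T=0$. By finite dimensionality, finitely many $\omega$ already force $T=0$.

Stack the corresponding identities from Proposition 5. They form a system for $(F_{ij})_{i\le j<n}$ whose analytic matrix is injective at $0$. By Lemma 3, $F=0$ near $p$, that is, $h=DY$ there.

Finally, $D^*D$ is elliptic and $D^*DY=D^*h\in H^{-1}_{\rm loc}$. Hence $Y\in H^1$ near $p$. ∎

## 6. Proof of Theorem C

We use an elementary fact. If $W\subsetneq\Omega$ is nonempty and open, then some coordinate ball $B\subset W$ has a boundary point $p\in\Omega\cap\partial W$. To find it, take the largest ball in $W$ centred at a point of $W$ close to $\Omega\cap\partial W$.

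Fix a ball $U_0\Subset U$.

**Scalar case.** Let $W$ be the component of $\Omega\setminus\operatorname{supp}f$ containing $U_0$. For $\zeta\in C_c^\infty(W)$,
$$\mathcal B_f(\Delta\zeta,\psi)=\int f\zeta\,G\psi=0.$$
So $\mathcal B_f$ is harmonic on $W$ in each argument. Unique continuation in one argument and then the other shows that it vanishes on $W$. If $W\ne\Omega$, Proposition 6 gives $f=0$ near a point of $\Omega\cap\partial W$, a contradiction.

**Tensor case.** The additional difficulty is to make the local vector fields agree when $M$ has nontrivial topology.

**Step 1: a canonical vector field.** For $\psi\in C_c^\infty(U_0)$, let $w_\psi\in H^1_0(M)$ solve
$$\int\langle dw_\psi,d\zeta\rangle=-\int\langle h,S(\zeta,G\psi)\rangle\qquad\text{for all }\zeta\in H_0^1(M).$$
Taking $\zeta=G\varphi$ gives $\mathcal B_h(\varphi,\psi)=\int w_\psi\varphi$ for all $\varphi\in C_c^\infty(\Omega)$.

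Call a point of $\Omega$ *good* if on some neighbourhood of it there is an $H^1$ field $X$ with
$$h=DX,\qquad X(G\psi)=-w_\psi\quad\text{for all }\psi\in C_c^\infty(U_0).\tag{10}$$
By Lemma 2, the second condition determines $X$. So these local fields patch together on the open set of good points. Every point of $U$ is good, with $X=0$. Let $W$ be the component of the good set containing $\overline{U_0}$.

**Step 2: continuation of the data.** For $\varphi,\psi\in C_c^\infty(W)$, define the symmetric form
$$\mathcal E(\varphi,\psi)=\mathcal B_h(\varphi,\psi)+\int\big(\varphi\,X(G\psi)+\psi\,X(G\varphi)\big).$$
By (10), it vanishes when one argument is supported in $U_0$.

For $\zeta\in C_c^\infty(W)$, the tensor $S(\zeta,G\psi)$ is compactly supported in $W$, where $h=DX$. So (1) gives $\mathcal E(\Delta\zeta,\psi)=0$. Thus $\mathcal E(\cdot,\psi)$ is harmonic on $W$ and vanishes on $U_0$. Therefore $\mathcal E=0$.

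**Step 3: $W=\Omega$.** Suppose not, and take $B\subset W$ and $p\in\partial B\cap\partial W\cap\Omega$ as above. By Lemma 2, choose $\psi_1,\dots,\psi_n\in C_c^\infty(U_0)$ such that the $d(G\psi_j)$ form a coframe near $p$.

The equations $X_1(G\psi_j)=-w_{\psi_j}$ define an $H^1$ field near $p$, which equals $X$ at points of $W$. Cut it off away from $p$ to obtain an $H^1$ field $X_1$ compactly supported in $\Omega$. Shrink $B$, keeping $p\in\partial B$, so that $X_1=X$ on $B$.

Then $h_1=h-DX_1$ vanishes on $B$. By (1), $\mathcal B_{h_1}=\mathcal E=0$ on $B$. Proposition 6 gives $h_1=DY$ on a connected neighbourhood $V_1$ of $p$, which we take disjoint from $U_0$.

The field $X_2=X_1+Y$ satisfies $h=DX_2$ on $V_1$. It equals $X$ on a nonempty open subset of $V_1\cap W$. For $\zeta\in C_c^\infty(V_1)$ and $\psi\in C_c^\infty(U_0)$, formula (1) gives
$$\int w_\psi\Delta\zeta=\int\langle DX_2,S(\zeta,G\psi)\rangle=-\int X_2(G\psi)\,\Delta\zeta .$$
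So $w_\psi+X_2(G\psi)$ is harmonic on $V_1$. It vanishes on an open subset, hence on all of $V_1$. Thus $p$ is good, contradicting $p\in\partial W$.

We conclude that $h=DX$ on $\Omega$, with $X|_U=0$. By Lemma 1, $X\in H^1(M)$. ∎

## 7. Proof of Theorem A

Let $\Gamma'\Subset\Gamma$ be nonempty and open. Choose a small $\varrho\in C_c^\infty(\Gamma)$ with $\varrho\ge0$ and $\varrho>0$ on $\Gamma'$. Enlarge $M$ inside the ambient manifold to the smooth domain
$$M'=M\cup\{\exp_x(t\nu):x\in\partial M,\ 0\le t\le\varrho(x)\}.$$
Put $U=\operatorname{int}M'\setminus M$, and extend $h$ and $f$ by zero.

If $G'$ is the Green operator of $M'$ and $\varphi\in C_c^\infty(U)$, then $G'\varphi|_M\in\mathcal H_\Gamma$. So Theorem C applies on $M'$. It gives $f=0$, which proves (II$_\Gamma$).

In the tensor case it gives $h=DX$ on $M$, with $X\in H^1(M)$ and $X|_{\Gamma'}=0$. By Lemma 1(2), $X$ does not change when $\Gamma'$ is enlarged. Hence $X|_\Gamma=0$.

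It remains to prove tangency when $\Gamma\ne\partial M$. Fix $v\in\mathcal H_\Gamma$ with nonnegative, nonzero boundary values. By Hopf's lemma, $\partial_\nu v\ne0$ everywhere on $\partial M\setminus\Gamma$.

Let $z\in H^1(M)$ be the harmonic extension of $\langle X,\nu\rangle\partial_\nu v\in H^{1/2}(\partial M)$. Then $z|_\Gamma=0$. By the hypothesis, (1) and (2),
$$\int_M\langle dz,du\rangle=\int_{\partial M}z\,\partial_\nu u=0\qquad(u\in\mathcal H_\Gamma).$$
So $z$ has zero Cauchy data on $\Gamma$. Its extension by zero across $\Gamma$ is harmonic, and unique continuation gives $z=0$. Therefore $\langle X,\nu\rangle=0$ on $\partial M$, and $X\in\mathcal X_\Gamma$.

Uniqueness and smoothness of $X$ follow from Lemma 1. ∎

## 8. Proof of Theorem B

**Density.** By Whitney's theorem, the double of $M$ is diffeomorphic to an analytic submanifold of a Euclidean space. Any smooth metric on $M$ extends to the double, and is then the pullback of a smooth symmetric tensor on the Euclidean space. Approximating the coefficients of that tensor by polynomials shows that the metrics covered by Theorem A are $C^\infty$-dense.

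**The $G_\delta$ property for one $\Gamma$.** Let $\mathscr H$ be the Hilbert space of $L^2$ symmetric 2-tensors, with the inner product of a fixed reference metric. The space $\mathcal X_\Gamma$ does not depend on $g$.

For $f_1,f_2\in C_c^\infty(\Gamma)$, let $\sigma_g(f_1,f_2)\in\mathscr H$ represent the derivative of $Q_g(f_1,f_2)$. By elliptic estimates, it depends continuously on $g$. So does $D_gX$ for each fixed $X\in\mathcal X_\Gamma$.

The space $D_g\mathcal X_\Gamma$ is closed by Lemma 1(2), and it is orthogonal to every $\sigma_g(f_1,f_2)$. Hence (I$_\Gamma$) holds exactly when
$$D_g\mathcal X_\Gamma+\operatorname{span}\{\sigma_g(f_1,f_2)\}\quad\text{is dense in }\mathscr H.$$
Let $(z_j)$ be a dense sequence in $\mathscr H$. Let $\mathcal U_{jk}$ be the set of metrics for which there are $X\in\mathcal X_\Gamma$ and finitely many pairs $(f_l,f_l')$ with
$$\Big\|z_j-D_gX-\sum_l\sigma_g(f_l,f_l')\Big\|<1/k.$$
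Each $\mathcal U_{jk}$ is open, and (I$_\Gamma$) holds exactly on $\bigcap_{j,k}\mathcal U_{jk}$. By the density step, this is a dense $G_\delta$. The same argument without $D_gX$ applies to (II$_\Gamma$).

**All $\Gamma$ at once.** Take a countable base $(\Gamma_i)$ of nonempty open subsets of $\partial M$, closed under finite unions. By Baire's theorem, both statements hold for all $\Gamma_i$ on a dense $G_\delta$ set of metrics.

Fix such a metric and any nonempty open $\Gamma$. Statement (II$_\Gamma$) follows by choosing one $\Gamma_i\subset\Gamma$.

If $h$ satisfies the hypothesis of (I$_\Gamma$), then for each $\Gamma_i\subset\Gamma$ we have $h=DX_i$ with $X_i\in\mathcal X_{\Gamma_i}$. By Lemma 1(2), $X_i$ and $X_j$ both equal the field obtained from $\Gamma_i\cup\Gamma_j$. So all these fields coincide, and the common field belongs to $\mathcal X_\Gamma$. ∎
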